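\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Intersections at singular points]{Intersections of differentially algebraic series at singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For solutions of algebraic differential equations in several variables, the known bounds on the multiplicity of a common zero require the equations to be nonsingular, or to have logarithmic singularities.

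We prove a bound with no condition on the singularity. If finitely many differentially algebraic series in $n$ variables generate a field of transcendence degree $\kappa$, then an isolated common zero of $n$ polynomials of degree $d$ in these series has multiplicity $O(d^\kappa)$. The exponent is optimal. The series may diverge and the singularity may be irregular. For non-isolated zeros we prove a {\L}ojasiewicz inequality and a Nullstellensatz with exponents polynomial in $d$.
\end{abstract}
\maketitle

\section{Introduction}

A polynomial of degree $d$, restricted to a trajectory of a polynomial vector field, either vanishes identically or vanishes to an order bounded in terms of $d$. Such multiplicity estimates are a basic tool in transcendence theory, where the point of interest is often a singular point of the field. Nesterenko \cite{Nes} proved a bound of optimal order that allows such points, under a hypothesis on invariant varieties called the D-property. See \cite{Bin1,Fon,BS} for later developments.

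In several variables one asks instead for the multiplicity of a common zero of $n$ functions. At a \emph{nonsingular} point of a system of $m$ functions in $n$ variables, that is, for Noetherian functions, Gabrielov and Khovanskii \cite{GK} obtained a bound of order $d^{2(n+m)}$. Binyamini and Novikov gave a different proof, with a larger exponent, using multiplicity operators \cite{BN1}. They went on to study non-isolated intersections in \cite{BN2}, where they note that singular points are much harder. Binyamini \cite{Bin2} obtained primitive recursive bounds for holomorphic solutions of systems with logarithmic singularities. We know of no published estimate for $n\ge2$ at an irregular singular point, or for divergent solutions. In this paper we prove estimates that hold at every singular point.

We first fix some notation. A series in $\C[[x_1,\dots,x_n]]$ is \emph{differentially algebraic} (DA) if its partial derivatives of all orders generate a field of finite transcendence degree over $\C$. Noetherian germs are DA. So are formal solutions of holonomic systems, and divergent series such as $\sum k!\,(x_1^2-x_2^3)^k$. We write
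\[
\mult(f_1,\dots,f_n)=\dim_\C\C[[x]]/(f_1,\dots,f_n).
\]
Let $\F=\bigcup_e\C((\tau^{1/e}))$, with valuation $\ord$ and derivation $\theta=\tau\,d/d\tau$. The order of a vector is the least order of its entries, and $b_0$ denotes the constant term of a series $b$. An \emph{arc} in $\C^M$ is a vector in $\F^M$ of positive order.

\begin{Thm*}[I]
Let $\psi_1,\dots,\psi_N\in\C[[x_1,\dots,x_n]]$ be DA, and let $\kappa$ be the transcendence degree of $\C(\psi)$ over $\C$. There is a constant $C$ such that for all polynomials $P_1,\dots,P_n$ of degree at most $d\ge1$,
\[
\mult(P_1(\psi),\dots,P_n(\psi))\le C d^{\kappa}
\]
whenever the left-hand side is finite.
\end{Thm*}

The exponent $\kappa$ is attained by every tuple $\psi$ that contains the coordinates. Both statements are proved in Corollary~\ref{cor:kappa}. They follow from Theorem~\ref{thm:bezout}, which allows a separate degree in each $\psi_j$. For $n=1$ one recovers Nesterenko's bound with no D-property assumed, and at a nonsingular point the exponent of \cite{GK} is halved. The main content is the singular case with $n\ge2$.

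\begin{Thm*}[II]
Let $\psi$ be as above. There are constants $C,K$ with the following property. Let $\mathfrak a\subset\C[[x]]$ be generated by any number of series $P_i(\psi)$ with $\deg P_i\le d$, where $d\ge1$.
\begin{enumerate}
\item If $\mathfrak a$ has order $\nu>0$ along an arc $x$, then $\mathfrak a$ vanishes on an arc $x'$ with $\ord(x-x')\ge\nu/(Cd^K)$.
\item $(\sqrt{\mathfrak a})^{k}\subset\mathfrak a$ for some $k\le Cd^K$.
\end{enumerate}
\end{Thm*}

Here the zero set may have any dimension. Part (1) is a {\L}ojasiewicz inequality; for real Noetherian functions such an inequality was proved in \cite{BN2}. Theorem II is proved in \S\ref{sec:nonisolated}.

As in \cite{Nes} and \cite[\S5.1]{BN1}, we cut an algebraic variety by successive hypersurfaces without losing much of its contact with the solution. At a nonsingular point, a variety that meets one leaf in an isolated point is generically transversal to the nearby leaves, and a Jacobian provides the next hypersurface. At a singular point this fails: the variety may be swept out by pieces of nearby leaves. We show that its distance to the given leaf then approximately solves a variational equation along an arc. The next statement prevents such a solution from being too small.

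\begin{Thm*}[III]
Let $0\neq S\in\C[[t_1,\dots,t_r]]$, and let $\cM=\C[[t]][1/S]^l$ carry a flat connection. There is a constant $C$ with the following property. Let $t$ be an arc with $\sigma=\ord S(t)<\infty$, and let $\nabla_\theta$ be the induced operator on $\F^l$. If $0\ne\omega\in\F^l$ and $b\in\F$ satisfy
\[
\ord(\nabla_\theta\omega-b\omega)>\ord\omega+C\sigma,
\]
then $|b_0-\ord\omega|\le C\sigma$.
\end{Thm*}

For $r=1$ this reflects the classical fact that a linear system has finitely many exponents. For $r>1$ the point is that $C$ does not depend on the arc. We deduce this in \S\ref{sec:exponents} from the theorem of Kedlaya and Mochizuki on good formal structures.

\section{Differentially algebraic graphs}

\subsection{Graphs, multiplicities and degrees}

Write the coordinates of $\C^M$ as $w=(t,u,v)$, with $t\in\C^r$ and $u\in\C^m$. Put $\widehat\cO=\C[[w]]$.

\begin{Def}
A \emph{graph of depth $r$} is a formal subvariety $\Lambda=\{u=\varphi(t)\}$, where $\varphi\in\C[[t]]^m$ is DA and $\varphi(0)=0$. Its ideal is $I=(u-\varphi(t))\subset\widehat\cO$. The graph is \emph{prepared} if the field $\C(t,\varphi)$ is stable under all $\partial/\partial t_i$.
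\end{Def}

From here on, $C$ denotes a constant depending only on $\Lambda$, which may change from one occurrence to the next.

The \emph{contact} $c_\Lambda(y)$ of an arc $y$ is the order of $u-\varphi(t)$ along $y$. An algebraic set $V$ \emph{meets $\Lambda$ only at the origin} if $I+I(V)\widehat\cO$ contains a power of the maximal ideal. For an irreducible $Z$ with this property, let $\mult_\Lambda Z$ be the Hilbert--Samuel multiplicity of $I$ in $\widehat\cO_{Z,0}$, or $0$ if $0\notin Z$.

Let $\bd=(d_1,\dots,d_M)$ be positive integers. A polynomial has \emph{degree $\le\bd$} if its degree in each $w_i$ is at most $d_i$. An algebraic set is \emph{defined in degree $\bd$} if it is the zero set of such polynomials. For irreducible $Z$, let $\deg_\bd Z\ge1$ be the degree of its closure in $(\PP^1)^M$ with respect to $\cO(\bd)$. We extend $\mult_\Lambda$ and $\deg_\bd$ to cycles by linearity. If $Q$ has degree $\le k\bd$ and does not vanish identically on $Z$, then its divisor $Z\cdot Q$ satisfies
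\begin{equation}\label{eq:degree}
\deg_\bd(Z\cdot Q)\le k\deg_\bd Z .
\end{equation}
Also $\deg_{k\bd}Z=k^{\dim Z}\deg_\bd Z$ and $\deg_{(\bd,1)}(Z\times\C)=(\dim Z+1)\deg_\bd Z$.

\subsection{Lifting to a larger space}

The following fact goes back to van den Dries \cite{vdD}. We include a proof for formal series.

\begin{Lem}\label{lem:weierstrass}
Write $t=(\tilde t,t_r)$. Let $f,\varphi\in\C[[t]]$ be DA, with $f$ regular in $t_r$, and let $W$ be the Weierstrass polynomial of $f$. Then the coefficients in $\C[[\tilde t]]$ of $W$, and of the remainder of $\varphi$ modulo $W$, are DA.
\end{Lem}
\begin{proof}
Let $\mathcal A$ be the algebra generated by $t$ and all derivatives of $f$ and $\varphi$. Let $\Omega$ be an algebraic closure of the fraction field of $\C[[\tilde t]]$. The derivations $\partial_i$, $i<r$, extend uniquely to $\Omega$. A root $\chi\in\Omega$ of $W$ defines an evaluation map $g\mapsto g(\chi)$ on $\C[[t]]$, and
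\[
\partial_i(g(\chi))=(\partial_ig)(\chi)+(\partial_rg)(\chi)\,\partial_i\chi .
\]
Indeed, this holds on $\C[[\tilde t]][t_r]$ and on $(W^2)$, which together span $\C[[t]]$.

Let $k$ be the multiplicity of $\chi$ and take $g=\partial_r^{k-1}f$. Then $g(\chi)=0$ and $(\partial_rg)(\chi)\neq0$. So $\partial_i\chi$ lies in the field generated by $\mathcal A(\chi)$, and this field is stable under the $\partial_i$. It has finite transcendence degree. The compositum of these fields over all roots has the same two properties. It contains the coefficients of $W$ and, by Hermite interpolation, those of the remainder.
\end{proof}

\begin{Lem}\label{lem:lift}
Let $\Lambda\subset\C^M$ be a graph of depth $r$. Consider the two cases
\begin{enumerate}
\item[(a)] $J=I$;
\item[(b)] $J=I+(S)$, where $S\in\C[t,u]$, $S(0)=0$ and $S(t,\varphi(t))\ne0$.
\end{enumerate}
In each case there are a graph $\Lambda'\subset\C^{M'}$ with ideal $I'$, and a polynomial embedding
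\[
\iota:\C^M\times\C^k\to\C^{M'},\qquad \iota(w,w')=(w,w',g(w,w')),\qquad \iota(0)=0,
\]
such that $\iota^*I'=J+(w'-\chi(w))$ for some $\chi\in\widehat\cO^{\,k}$ with $\chi(0)=0$. In case (a), $\Lambda'$ is prepared of depth $r$. In case (b), it has depth $r-1$.
\end{Lem}
\begin{proof}
(a) Choose $h$ so that $t$ and the derivatives of $\varphi$ of order $\le h$ contain a transcendence basis of the field generated by $t$ and all derivatives. Differentiating minimal polynomials shows that $t$ and the derivatives of order $\le h+1$ generate a differential field. Let $\chi$ consist of these derivatives minus their values at $0$, and let $\iota$ be the identity.

(b) Choose $\tilde t_i=t_i+c_it_r$, $i<r$, so that $S(t,\varphi(t))$ is regular in $t_r$ in the coordinates $(\tilde t,t_r)$. Write
\[
W=t_r^h+\sum_{j<h}a_j(\tilde t)t_r^j,\qquad \varphi\equiv\sum_{j<h}b_j(\tilde t)t_r^j \pmod W,
\]
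where $W$ is its Weierstrass polynomial. By Lemma~\ref{lem:weierstrass} the $a_j$ and $b_j$ are DA. Introduce new coordinates $T,A_j,B_j$, with $B_j$ centered at $b_j(0)$, and let
\[
\Lambda'=\{A_j=a_j(T),\ B_j=b_j(T)\text{ for }0\le j<h\}.
\]
The old coordinates $w$ now play the role of $v$. Take $w'=(A_j,B_j)_{j\ge1}$ and $\chi=(a_j,b_j)_{j\ge1}$, and define $\iota$ by
\[
T=\tilde t,\qquad A_0=-t_r^h-\sum_{j\ge1}A_jt_r^j,\qquad B_0=u-\sum_{j\ge1}B_jt_r^j .
\]
Modulo $w'-\chi$, the remaining generators of $I'$ become $-W$ and $u-\sum b_jt_r^j$. These generate $I+(S)$.
\end{proof}

Let $V$ be defined in degree $\bd$ and let $Z\subset V$ be irreducible. In case (b) assume $V\subset\{S=0\}$. Put $V'=\iota(V\times\C^k)$, $Z'=\iota(Z\times\C^k)$ and $\bd'=(\bd,1,\dots,1)$. The lemma has three consequences.
\begin{enumerate}
\item[(L1)] $V'$ is defined in degree $C\bd'$, and $\deg_{\bd'}Z'\le C\deg_\bd Z$. This follows from \eqref{eq:degree}, since $Z'$ is cut out of $Z\times\C^{M'-M}$ by the fixed equations of the image of $\iota$.
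\item[(L2)] An arc $y$ in $V$ lifts to the arc $\iota(y,\chi(y))$ in $V'$, with the same contact. Every arc in $V'\cap\Lambda'$ projects to an arc in $V\cap\Lambda$.
\item[(L3)] If $V$ meets $\Lambda$ only at the origin, then the same holds for $V'$ and $\Lambda'$, and $\mult_{\Lambda'}Z'=\mult_\Lambda Z$. Indeed, with $\zeta=w'-\chi$ we have $\widehat\cO_{Z',0}=\widehat\cO_{Z,0}[[\zeta]]$, and $I'$ becomes $I+(\zeta)$.
\end{enumerate}

\subsection{The variational connection}\label{sec:foliation}

Let $\Lambda$ be prepared and let $X\subset\C^M$ be its Zariski closure, so that $\C[X]=\C[t,\varphi][v]$. If $r=0$, then $X=\Lambda$, and we put $S=0$.

Suppose $r\ge1$. Denote the coordinates $(t,v)$ on $\Lambda$ by $x_i$. The derivations $\xi_i=\partial/\partial x_i$ of $\C(X)$ commute. Renumber so that $t,v,u_1,\dots,u_l$ is a transcendence basis of $\C(X)$. Choose $S\in\C[t,u]$, nonzero on $X$ and with $S(0)=0$, such that $A=\C[X][1/S]$ has the following two properties.
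\begin{itemize}
\item It is stable under the $\xi_i$.
\item There are equations $F=(F_1,\dots,F_{m-l})$ of $X$ whose Jacobian determinant in $u_{l+1},\dots,u_m$ is invertible in $A$.
\end{itemize}
Then $X\setminus\{S=0\}$ is smooth. Let $D_1,\dots,D_l$ be the derivations $\partial/\partial u_1,\dots,\partial/\partial u_l$ of $A$ with respect to the chosen transcendence basis. Together with the $\xi_i$ they form a frame of the tangent bundle.

For $f\in A$ let $Df$ be the column $(D_1f,\dots,D_lf)$. Put $G_i=(D_j\xi_iu_k)_{j,k\le l}$ and $\nabla_i=\xi_i+G_i$. Since $[D_j,\xi_i]=\sum_k(D_j\xi_iu_k)D_k$, we have
\begin{equation}\label{eq:bott}
\nabla_i(Df)=D(\xi_if).
\end{equation}
Taking $f=u_1,\dots,u_l$ shows that the $\nabla_i$ commute. The $G_i$ do not involve $v$, and they vanish for the directions $v$. Restricting to $\Lambda$ therefore gives a flat connection on $\C[[t]][1/S(t,\varphi(t))]^l$, the \emph{variational connection} of $\Lambda$.

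\section{Exponents along arcs}\label{sec:exponents}

\subsection{One variable}

Let $E$ be a field of characteristic zero. An operator $\nabla=\theta+q+R$ on $E((\tau^{1/e}))^l$ is in \emph{normal form} if the space splits into coordinate blocks with the following properties. On each block $q$ is a scalar series with zero constant term. The matrix $R$ preserves the blocks and has entries in $E[[\tau^{1/e}]]$. We write $R_0$ for its value at $\tau=0$. By the Hukuhara--Levelt--Turrittin theorem, every connection over $E((\tau))$ takes such a form over some $\overline E((\tau^{1/e}))$.

\begin{Lem}\label{lem:indicial}
Let $\nabla$ be in normal form, let $b$ be a scalar series, and let $\omega\ne0$. If $\ord((\nabla-b)^k\omega)>\ord\omega$ for some $k\ge1$, then $b_0-\ord\omega$ is an eigenvalue of $R_0$.
\end{Lem}
\begin{proof}
Restrict to a block on which $\omega$ attains its order $\mu$. If $q-b$ had a pole there, each application of $\nabla-b$ would lower the order. So $q-b$ has no pole, and its constant term is $-b_0$. The coefficient of $\tau^\mu$ in $(\nabla-b)^k\omega$ is then $(\mu+R_0-b_0)^k$ applied to the leading coefficient of $\omega$, and it vanishes.
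\end{proof}

\subsection{Several variables}

We use the following consequence of Kedlaya's theorem \cite[Theorem 8.1.3]{Ked2}, together with the description of regular modules in \cite[\S4.1]{Ked1}. For algebraic connections the theorem is due to Mochizuki \cite{Moc}.

\begin{Thm}[Kedlaya]\label{thm:kedlaya}
Let $\cM$ be as in Theorem III. There is a proper birational map $\pi:T\to\Spec\C[[t]]$, with $T$ regular and $W=\pi^{-1}\{S=0\}$ a normal crossings divisor, having the following property. Let $p\in T$ be a closed point, with formal coordinates $z$ in which $W=\{z_1\cdots z_k=0\}$. Then for some $e$, over the ring
\begin{equation}\label{eq:ring}
\C[[z_1^{1/e},\dots,z_k^{1/e},z_{k+1},\dots,z_r]][(z_1\cdots z_k)^{-1}],
\end{equation}
$\pi^*\cM$ is a direct sum of modules, each having a basis in which
\[
\nabla=d+dg+\sum_{i\le k}R_i\,\frac{dz_i}{z_i}.
\]
Here $g$ is an element of the ring \eqref{eq:ring}, and the $R_i$ are commuting constant matrices.
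\end{Thm}

After splitting further, each $R_i$ has a single eigenvalue $\lambda_i$ on each summand. After multiplying the basis of each summand by a monomial, $0\le\operatorname{Re}\lambda_i<1$. We call the result a \emph{good basis} at $p$. There are in general infinitely many closed points, so we need uniformity in $p$.

\begin{Lem}\label{lem:uniform}
There is a constant $c$ such that every closed point has a good basis satisfying the following. All $|\lambda_i|\le c$, and the transition matrix to the standard basis of $\cM$, as well as its inverse, has poles of order at most $c$ along each $\{z_i=0\}$.
\end{Lem}
\begin{proof}
Cover the closed fiber of $\pi$ by finitely many \'etale charts, each with coordinates $z_1,\dots,z_r$ in which $W$ is a union of coordinate hyperplanes. Up to translation, these are formal coordinates at each closed point of the chart lying over the origin. It suffices to treat one chart and one irreducible component of $W$, lying in $\{z_i=0\}$.

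The completed local ring at the generic point of this component is $E[[z_i]]$, where $E$ is the kernel of $\partial/\partial z_i$. Let $\nabla_i$ be the covariant derivative along $z_i\partial/\partial z_i$. Fix once and for all a basis over some $\overline E((z_i^{1/e_0}))$ in which $\nabla_i$ is in normal form. Orders in $z_i$ computed in this basis and in the standard basis differ by a bounded amount.

Let $p$ lie on this component. Expansion in $z_i$ embeds the ring \eqref{eq:ring} in $E_p((z_i^{1/e}))$ for an algebraically closed field $E_p\supset\overline E$. This is compatible with $E[[z_i]]$ and with $z_i\partial/\partial z_i$. A vector $\omega$ of a good basis is killed by a power of $\nabla_i-b$, where $b=z_i\,\partial g/\partial z_i+\lambda_i$. As a series in $z_i$, $b$ has constant term $\lambda_i$.

Apply Lemma~\ref{lem:indicial} in the fixed basis. It shows that $\lambda_i$ minus the order of $\omega$ in that basis is a complex number lying in a fixed finite set. Hence $|\lambda_i-\ord_{z_i}\omega|$ is bounded independently of $p$. Since $0\le\operatorname{Re}\lambda_i<1$, both $|\lambda_i|$ and $|\ord_{z_i}\omega|$ are bounded. The same argument for the dual basis of the dual connection bounds the inverse matrix.
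\end{proof}

\begin{proof}[Proof of Theorem III]
Since $\pi$ is proper and surjective and $\F$ is algebraically closed, the arc lifts to an arc $z(\tau)$ centered at a closed point $p$. As $z_1\cdots z_k$ divides $S\circ\pi$, we have $\sum_{i\le k}\ord z_i\le\sigma$. By Lemma~\ref{lem:uniform}, passing to a good basis changes the orders of vectors by at most $c\sigma$. In that basis, on each summand,
\[
\nabla_\theta=\theta+\theta\bigl(g(z(\tau))\bigr)+\sum_{i\le k}R_i\,\frac{\theta z_i}{z_i}.
\]
This is a normal form, because a series in the image of $\theta$ has zero constant term. Here $R_0=\sum(\ord z_i)R_i$, whose eigenvalues have absolute value at most $c\sigma$. Lemma~\ref{lem:indicial} gives the result with $C=2c$.
\end{proof}

\section{Algebraic varieties near a graph}

In this section $\Lambda$ is prepared, and we use the notation of \S\ref{sec:foliation}.

\subsection{Smooth strata of small degree}

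Passing to the radical of an ideal can raise degrees by a power, which would spoil the exponent in Theorem I. We avoid this with a standard use of multiplier ideals, going back to Esnault and Viehweg \cite{EV}; see \cite[Chapters 9--10]{Laz}.

\begin{Lem}\label{lem:radical}
Let $V\subset\C^M$ be defined in degree $\bd$ and let $Z\subset V$ be irreducible. There are polynomials of degree $\le(2M+1)\bd$ whose zero set lies between $Z$ and $V$, and which generate a radical ideal at the generic point of $Z$.
\end{Lem}
\begin{proof}
We may assume $V\neq\C^M$. View the equations of $V$ as sections of $L=\cO(\bd)$ on $P=(\PP^1)^M$, and let $\mathfrak b$ be the ideal sheaf they generate. Let $\lambda\le M$ be the log canonical threshold of $\mathfrak b$ at the generic point of $Z$, and let $\mathcal J=\mathcal J(\mathfrak b^\lambda)$ be the multiplier ideal. Its zero set contains $Z$ and lies in that of $\mathfrak b$.

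On a log resolution, the divisor defining $\mathcal J$ has coefficient at least $-1$ along every prime divisor whose image contains $Z$. Hence $\mathcal J$ is radical at the generic point of $Z$. By Nadel vanishing \cite[\S9.4]{Laz}, $H^i(P,\mathcal J\otimes K_P\otimes L^k)=0$ for $i>0$ and $k>M$. By Castelnuovo--Mumford regularity, $\mathcal J\otimes K_P\otimes L^{2M+1}$ is globally generated. So is $K_P^{-1}$, and therefore so is $\mathcal J\otimes L^{2M+1}$.
\end{proof}

\begin{Lem}\label{lem:stratum}
Let $V$ be defined in degree $\bd$, and let $Z\subset V\cap X$ be irreducible and not contained in $\{S=0\}$. There is an irreducible $Y$ with $Z\subset Y\subset V\cap X$, of codimension $s+c$ in $X$, and there are polynomials
\[
E'=(E'_1,\dots,E'_s),\qquad E''=(E''_1,\dots,E''_c)
\]
of degree $\le C\bd$ vanishing on $Y$, such that
\begin{enumerate}
\item some $s\times s$ minor $\Delta'$ of $(\xi_iE'_j)$ is nonzero on $Z$;
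\item $\xi_iE''=0$ on $Y$ for every $i$;
\item some $c\times c$ minor $\Delta''$ of $(D_iE''_j)$ is nonzero on $Z$.
\end{enumerate}
The numbers $s$ and $c$ may be zero.
\end{Lem}
\begin{proof}
Start with the equations $\cE$ of $V\cap X$ and repeat the following step. Replace $\cE$ by the polynomials given by Lemma~\ref{lem:radical}. Let $\delta$ be the largest dimension of a component of their zero set that contains $Z$.

Suppose the zero set is singular at the generic point of $Z$. Then add to $\cE$ the minors of size $M-\delta$ of its Jacobian matrix. They vanish on $Z$. They do not all vanish on any $\delta$-dimensional component containing $Z$, because the ideal is radical there.

Otherwise let $Y$ be the unique component containing $Z$, and let $s$ be the generic rank of $(\xi_iE)_{E\in\cE}$ on $Y$. If the generic rank on $Z$ is less than $s$, add the minors of size $s$, clearing denominators by a fixed power of $S$. If the two ranks are equal, stop.

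Each repetition lowers $\delta$ and multiplies degrees by a constant. So we stop after at most $M+1$ steps, with $\cE$ of degree $\le C\bd$.

Choose $E'\subset\cE$ satisfying (1). Choose $E''\subset\cE$ so that $dE',dE''$ form a basis of the conormal space of $Y$ in $X$ at the generic point of $Z$. Replace $E''_j$ by $\Delta'E''_j-\sum_kb_{jk}E'_k$, where the $b_{jk}$ are given by Cramer's rule, and clear denominators. On $Y$, each $\xi_iE''_j$ is now a multiple of a minor of size $s+1$, so (2) holds. The differentials $dE''_j$ are still independent and they annihilate the $\xi_i$, which gives (3).
\end{proof}

\subsection{Arcs of high contact}

We use Hensel's lemma in the following form. Suppose $k$ polynomials or power series $f$ have a $k\times k$ Jacobian minor of order $\delta$ at an arc $x$, and $\ord f(x)>2\delta$. Then they have a zero $x'$ with $\ord(x-x')\ge\ord f(x)-\delta$. The next lemma says on which component this zero lies.

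\begin{Lem}\label{lem:newton}
Let $f=(f_1,\dots,f_k)$ be polynomials, and let $y$ be an arc in an irreducible component $Y$ of $\{f=0\}$. Suppose a $k\times k$ Jacobian minor of $f$ has order $\delta<\infty$ at $y$. If $\ord(x-y)>2\delta$, then $Y$ contains an arc $y'$ with $\ord(x-y')\ge\ord f(x)-\delta$.
\end{Lem}
\begin{proof}
Apply Hensel's lemma over $\C[\eta][[\tau^{1/e}]]$ to $x_\eta=y+\eta(x-y)$. We get a unique zero $y_\eta$ of $f$ that differs from $x_\eta$ only in the $k$ variables of the minor, by terms of order greater than $\delta$. By uniqueness $y_0=y$, and $y'=y_1$ satisfies the stated estimate. The ring is a domain, so $y_\eta$ lies in one component of $\{f=0\}$. This component contains the smooth point $y$, so it is $Y$.
\end{proof}

The following proposition is the main step in the proofs of Theorems I and II. It plays the role that the relation between multiplicity operators and integral closure plays in \cite{BN1}.

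\begin{Prop}\label{prop:main}
Let $V$ be defined in degree $\bd$, and let $Z\subset V$ be irreducible and not contained in $X\cap\{S=0\}$. There is a polynomial $Q$ of degree $\le C\bd$, nonzero on $Z$ and with $Q(0)=0$, that has the following property. If $y$ is an arc in $Z$ with $Q(y)\neq0$ and
\[
c_\Lambda(y)>C\ord Q(y),
\]
then $V\cap\Lambda$ contains a nonzero arc $x$ with $\ord(x-y)\ge c_\Lambda(y)/2$.
\end{Prop}
\begin{proof}
If $Z\not\subset X$, let $Q$ be one of a fixed finite set of equations of $X$. Then $Q\in I$, so $c_\Lambda(y)\le\ord Q(y)$ and there is nothing to prove.

Assume $Z\subset X$, so that $r\ge1$, and apply Lemma~\ref{lem:stratum}. For a fixed $a$, the functions $S^a\Delta'$ and $S^a\Delta''$ are represented by polynomials of degree $\le C\bd$. Put
\[
Q=S\cdot S^a\Delta'\cdot S^a\Delta'',\qquad q=\ord Q(y),\qquad \mu=c_\Lambda(y).
\]
We may assume $\mu<\infty$, since otherwise $x=y$ works. We write $O(\nu)$ for a quantity of order at least $\nu-Cq$, and we assume that $\mu/q$ exceeds all the constants that occur below.

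Every function on $X$ used below is a polynomial over $\C$ divided by a bounded power of $S$. At arcs close to $y$ such a function is $O(0)$. Its values at two such arcs differ by $O(\nu)$ if the arcs do. These estimates do not depend on the degree of the polynomial. At such arcs, $1/\Delta'$ and $1/\Delta''$ are also $O(0)$.

\emph{Step 1: two auxiliary arcs.}
The arc in $\Lambda$ with the same $t$ and $v$ as $y$ differs from $y$ by $O(\mu)$. Apply Hensel's lemma to $E'|_\Lambda$, using the minor $\Delta'$. We obtain an arc $x$ in $\Lambda$ with
\[
E'(x)=0,\qquad x-y=O(\mu).
\]
In particular $Q(x)\ne0$, so $x\neq0$. Put $\rho=E''(x)$ and $\nu=\ord\rho$. Then $\nu\ge\mu-Cq$.

Let $f=(F,E',E'')$. Evaluate $df$ on the vectors $\partial/\partial u_{l+1},\dots,\partial/\partial u_m$, and on the $\xi_i$ and $D_j$ that occur in $\Delta'$ and $\Delta''$. On $Y$ the resulting matrix is block triangular. Its determinant is $\Delta'\Delta''$ times a fixed unit of $A$. By the Cauchy--Binet formula, some maximal Jacobian minor of $f$ has order at most $Cq$ at $y$. Since $f$ has as many entries as the codimension of $Y$ in $\C^M$, the variety $Y$ is a component of $\{f=0\}$.

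Lemma~\ref{lem:newton} now gives an arc $y'$ in $Y$ with $x-y'=O(\nu)$. If $\rho=0$, which includes the case $c=0$, then $x=y'$ lies in $V\cap\Lambda$ and we are done. We assume $\nu<\infty$ and derive a contradiction.

\emph{Step 2: an equation for $\rho$.}
The entries of $\xi_iE''$ vanish on $Y$. So the differentials of their numerators at $y'$ are combinations of the entries of $df(y')$, with coefficients $O(0)$ by Cramer's rule. In particular, on the tangent space of $X$ at $y'$,
\begin{equation}\label{eq:B}
d(\xi_iE'')=B_i\,dE''+B_i'\,dE',
\end{equation}
where $B_i,B'_i$ are matrices over $\F$ that are $O(0)$. We have $f(x)=(0,0,\rho)$, and Taylor's formula at $y'$ gives $f(x)=df(y')(x-y')+O(2\nu)$. Applying Taylor's formula to the numerators as well, we get
\[
(\xi_iE'')(x)=B_i\rho+O(2\nu).
\]
Let $a_i=\theta x_i$, where $x_i$ are the coordinates $(t,v)$ of the arc $x$. Since $x$ lies in $\Lambda$, we have $\theta(g(x))=\sum a_i(\xi_ig)(x)$ for every $g\in A$. With $B=\sum a_iB_i$ and $B'=\sum a_iB_i'$, this yields
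\begin{equation}\label{eq:rho}
\theta\rho=B\rho+O(2\nu).
\end{equation}

\emph{Step 3: the same equation for the conormal vectors.}
Evaluate \eqref{eq:B} on $\xi_k$. Since $\xi_kE''=0$ on $Y$ and the $\xi_i$ commute,
\[
B_i'\,(\xi_kE')(y')=B_k'\,(\xi_iE')(y').
\]
Multiply by $a_i$ and sum over $i$. As $E'(x)=0$,
\[
B'\,(\xi_kE')(y')=B_k'\bigl(\theta(E'(x))+O(\nu)\bigr)=O(\nu).
\]
Letting $k$ run over the indices occurring in $\Delta'$ gives $B'=O(\nu)$.

Put $p_j=(DE''_j)(x)\in\F^l$, and let $\nabla_\theta$ be the variational connection along $x$. By \eqref{eq:bott},
\[
\nabla_\theta p_j=\sum_ia_i\,(D\xi_iE''_j)(x)=\sum_ia_i\,(D\xi_iE''_j)(y')+O(\nu).
\]
Evaluating \eqref{eq:B} on $D_1,\dots,D_l$ and using $B'=O(\nu)$, we obtain
\begin{equation}\label{eq:p}
\nabla_\theta p_j=\sum_kB_{jk}\,p_k+O(\nu).
\end{equation}

\emph{Step 4: comparison of exponents.}
Define
\[
\omega=p_1\wedge\dots\wedge p_c,\qquad
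\omega'=\sum_j(-1)^{j-1}\rho_j\,p_1\wedge\dots\wedge\widehat{p_j}\wedge\dots\wedge p_c .
\]
Adjoin a horizontal basis vector $p_0$. Then $\omega+p_0\wedge\omega'$ is the exterior product of the vectors $\rho_jp_0+p_j$. So \eqref{eq:rho} and \eqref{eq:p} give, with $b=\tr B$,
\[
\nabla_\theta\omega=b\,\omega+O(\nu),\qquad \nabla_\theta\omega'=b\,\omega'+O(2\nu).
\]
One coordinate of $\omega$ is $\Delta''(x)$, so $|\ord\omega|\le Cq$. Moreover $\omega'=O(\nu)$ and $p_j\wedge\omega'=\rho_j\omega$, so $|\ord\omega'-\nu|\le Cq$.

Apply Theorem III to the exterior algebra of the variational connection, with $\sigma=\ord S(x)\le q$. Both $\ord\omega$ and $\ord\omega'$ lie within $Cq$ of the same number $b_0$. Hence $\nu\le Cq$, contradicting $\nu\ge\mu-Cq$.
\end{proof}

\section{Applications to intersections}

\subsection{Isolated intersections}

We first convert an inequality along arcs into an inequality of multiplicities. We write $e(\cdot)$ for Hilbert--Samuel multiplicity and refer to \cite{HS} for its standard properties.

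\begin{Lem}\label{lem:cut}
Let $Z\ni0$ be irreducible of dimension $j\ge1$, meeting $\Lambda$ only at the origin. Let $Q$ be a polynomial, nonzero on $Z$, with $Q(0)=0$. Suppose that $c_\Lambda(y)\le C\ord Q(y)$ for all arcs $y$ in $Z$ with $Q(y)\ne0$. Then
\[
\mult_\Lambda Z\le C\mult_\Lambda(Z\cdot Q).
\]
\end{Lem}
\begin{proof}
Let $R=\widehat\cO_{Z,0}$. Choose $h=(h_1,\dots,h_{j-1})$ in $I$ generating a reduction of $I$ in $R/Q$. Then $(h,Q)$ is a system of parameters. The minimal primes over $(h)$ define finitely many curve branches $\Gamma$, on which $Q\neq0$. By the associativity formula \cite{Lech}, there are positive integers $m_\Gamma$ such that
\[
e(h,g;R)=\sum m_\Gamma\ord_\Gamma g
\]
for every system of parameters $(h,g)$. Choose $g\in I$ with $\ord_\Gamma g=\ord_\Gamma I$ for all $\Gamma$. Then
\[
e(I;R)\le e(h,g;R)\le C\,e(h,Q;R)=C\,e(h;R/Q)=C\,e(I;R/Q).
\]
By additivity over components, $e(I;R/Q)=\mult_\Lambda(Z\cdot Q)$.
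\end{proof}

\begin{Thm}\label{thm:cycle}
Let $\Lambda$ be a graph. If $V$ is defined in degree $\bd$ and meets $\Lambda$ only at the origin, then every irreducible $Z\subset V$ satisfies
\[
\mult_\Lambda Z\le C\deg_\bd Z .
\]
\end{Thm}
\begin{proof}
We use induction on the depth $r$. By Lemma~\ref{lem:lift}(a), (L1) and (L3), we may assume that $\Lambda$ is prepared. For this fixed graph we use a second induction on $\dim Z$. If $0\notin Z$ or $Z=\{0\}$, then $\mult_\Lambda Z\le1$. Assume $0\in Z$ and $\dim Z\ge1$.

Suppose $Z\subset X\cap\{S=0\}$. Then $r\ge1$, since for $r=0$ we would have $Z\subset\Lambda$. Replace $V$ by $V\cap\{S=0\}$ and apply Lemma~\ref{lem:lift}(b). The new graph depends only on $\Lambda$ and has depth $r-1$. The bound follows from (L1), (L3) and the first induction.

Otherwise take $Q$ from Proposition~\ref{prop:main}. The set $V\cap\Lambda$ contains no nonzero arc, so the hypothesis of Lemma~\ref{lem:cut} holds. The components of $Z\cdot Q$ lie in the same $V$. By the second induction and \eqref{eq:degree},
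\[
\mult_\Lambda Z\le C\mult_\Lambda(Z\cdot Q)\le C\deg_\bd(Z\cdot Q)\le C\deg_\bd Z. \qedhere
\]
\end{proof}

\begin{Thm}\label{thm:bezout}
Let $\psi_1,\dots,\psi_N\in\C[[x_1,\dots,x_n]]$ be DA. There is a constant $C$ such that, if $P_1,\dots,P_n$ have degree at most $d_j\ge1$ in the $j$-th variable for each $j$, then
\[
\mult(P_1(\psi),\dots,P_n(\psi))\le C\,d_1\cdots d_N
\]
whenever the left-hand side is finite.
\end{Thm}
\begin{proof}
After a translation, $\psi(0)=0$. Let $\Lambda=\{u=\psi(t)\}\subset\C^{n+N}$, let $V=\{P(u)=0\}$, and put $\bd=(1,\dots,1,d_1,\dots,d_N)$. We may assume that the multiplicity is finite and positive. Then $(u-\psi,P)$ is a regular sequence in $\widehat\cO$, so $\widehat\cO/(P)$ is Cohen--Macaulay. Hence the multiplicity equals
\[
e(I;\widehat\cO/(P))=\mult_\Lambda[V],
\]
where $[V]$ is the part of the cycle of the scheme $\{P=0\}$ passing through the origin. This cycle is obtained by intersecting with $P_1,\dots,P_n$ in turn and discarding components that miss the origin. By \eqref{eq:degree},
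\[
\deg_\bd[V]\le\deg_\bd\C^{n+N}=(n+N)!\,d_1\cdots d_N .
\]
Now apply Theorem~\ref{thm:cycle}.
\end{proof}

\begin{Cor}\label{cor:kappa}
Theorem I holds. If $x_1,\dots,x_n$ are among the $\psi_j$, then for some $c>0$ and every $d$ there are $P_1,\dots,P_n$ of degree at most $d$ for which the multiplicity is finite and at least $c\,d^\kappa$.
\end{Cor}
\begin{proof}
By projective Noether normalization there are linear forms $\ell_1,\dots,\ell_\kappa$ in $\psi$ such that each $\psi_j$ satisfies an equation
\[
\psi_j^{h}+\sum_{i=1}^h c_{ji}(\ell)\,\psi_j^{h-i}=0,\qquad \deg c_{ji}\le i .
\]
Dividing by these equations, we rewrite $P_i(\psi)$ as a polynomial in $(\psi,\ell)$ of degree less than $h$ in each $\psi_j$ and at most $d$ in each $\ell_j$. Theorem~\ref{thm:bezout} for the tuple $(\psi,\ell)$ gives Theorem I.

For the lower bound, renumber so that $x,\psi_1,\dots,\psi_{\kappa-n}$ are algebraically independent. Substitute $x=\tau a$ with $a=(1,a_2,\dots,a_n)$. The series $\tau,\psi_1(\tau a),\dots,\psi_{\kappa-n}(\tau a)$ are algebraically independent over $\C(a)$, and their coefficients are polynomials in $a$. So they remain independent over $\C$ when $a$ is specialized outside a countable union of proper subvarieties.

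Fix such an $a$. By linear algebra, some $P_1(\psi)$ with $\deg P_1\le d$ vanishes on the line $\C a$ to a finite order that is at least $\binom{d+\kappa-n+1}{d}-1$. Taking $P_i=(x_i-a_ix_1)^d$ for $i\ge2$ multiplies this order by $d^{n-1}$.
\end{proof}

The freedom to use different degrees lets us add derivatives without changing the exponent.

\begin{Cor}
In the setting of Theorem I, if $\deg P\le d$ and $P(\psi)$ has an isolated critical point at the origin, then its Milnor number is at most $Cd^\kappa$.
\end{Cor}
\begin{proof}
We have $\partial_i(P(\psi))=\sum_j(\partial_jP)(\psi)\,\partial_i\psi_j$. Rewrite the $(\partial_jP)(\psi)$ as in the previous proof. Then apply Theorem~\ref{thm:bezout} to $(\psi,\ell,\partial_i\psi_j)$, with degree one in each $\partial_i\psi_j$.
\end{proof}

\subsection{Non-isolated intersections}\label{sec:nonisolated}

In this subsection degrees are total degrees. We start with the algebraic case.

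\begin{Lem}\label{lem:algebraic}
Let $V\subset\C^M$ be the zero set of polynomials of degree at most $D$, where $D\ge3$. If they all have order at least $\nu>0$ along an arc $x$, then $V$ contains an arc $y$ with $\ord(x-y)\ge\nu/D^{3M}$.
\end{Lem}
\begin{proof}
By Koll\'ar's theorem \cite{Kol}, the given polynomials generate an ideal containing $I(V)^{D^M}$. The degrees of the components of $V$ add up to at most $D^M$. So for some component $Z$, the ideal $I(Z)$ has order at least $\nu/D^{2M}$ along $x$.

Choose a linear projection $\pi$ that is finite from $Z$ onto $\C^{\dim Z}$. Let $y_i$ be the points of $Z(\F)$ over $\pi(x)$. Choose a linear form $\ell$ with $\ord\ell(x-y_i)=\ord(x-y_i)$ for all $i$. The minimal polynomial of $\ell|_Z$ over $\C[\pi]$ gives an element of $I(Z)$. Its value at $x$ is a product of at most $\deg Z$ factors of the form $\ell(x-y_i)$. One of these factors has order at least $\nu/D^{3M}$.
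\end{proof}

\begin{Thm}\label{thm:approx}
For every graph $\Lambda$ there are constants $C,K$ with the following property. If $V$ is the zero set of polynomials of degree at most $d$ and $y$ is an arc in $V$, then $V\cap\Lambda$ contains an arc $x$ with
\[
\ord(x-y)\ge c_\Lambda(y)/(Cd^K).
\]
\end{Thm}
\begin{proof}
We use induction on the depth. By Lemma~\ref{lem:lift}(a), (L1) and (L2), we may assume that $\Lambda$ is prepared, and we then use induction on $\dim V$. Put $\mu=c_\Lambda(y)$. We may assume $\mu<\infty$, and so $y\ne0$.

Replace $V$ by an irreducible component $Z$ containing $y$. It has degree at most $d^M$, so it is the zero set of polynomials of degree at most $d^M$.

If $Z\subset X\cap\{S=0\}$, then $r\ge1$, because $y\notin\Lambda$. We conclude by Lemma~\ref{lem:lift}(b), (L1), (L2) and the induction on the depth.

Otherwise apply Proposition~\ref{prop:main} with $V=Z$. Either it provides the required arc, or $\ord Q(y)\ge\mu/C$. In the second case Lemma~\ref{lem:algebraic} gives an arc $y_1$ in $Z\cap\{Q=0\}$ with
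\[
\ord(y-y_1)\ge\mu_1:=\mu/(Cd^{3M^2}).
\]
Then $c_\Lambda(y_1)\ge\mu_1$, and the induction on the dimension applies to $Z\cap\{Q=0\}$ and $y_1$.
\end{proof}

\begin{proof}[Proof of Theorem II]
Translate so that $\psi(0)=0$. Let $\Lambda=\{u=\psi(t)\}$, and let $V$ be the zero set of the $P_i(u)$. Lemma~\ref{lem:algebraic}, applied to the arc $(x,\psi(x))$, gives an arc $y$ in $V$ that agrees with it to order at least $\nu/(Cd^{3M})$. The contact of $y$ with $\Lambda$ is at least this number, and Theorem~\ref{thm:approx} proves (1).

Every element of $\sqrt{\mathfrak a}$ vanishes on $x'$. So by (1), the order of $\sqrt{\mathfrak a}$ along any arc is at least $1/k$ times that of $\mathfrak a$, where $k=\lceil Cd^K\rceil$. By the valuative criterion, $(\sqrt{\mathfrak a})^k$ lies in the integral closure of $\mathfrak a$. The Brian\c con--Skoda theorem \cite[Chapter 13]{HS} then gives $(\sqrt{\mathfrak a})^{nk}\subset\mathfrak a$.
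\end{proof}

\subsection{Concluding remarks}

At a nonsingular point, the constant of \cite{GK} depends only on the dimensions and on the degrees of the differential equations. This is impossible at a singular point: the series $x^k$ solves $xf'=kf$, an equation of fixed degree, and has multiplicity $k$. In our proof this dependence enters through the exponents in Theorem III and through the Weierstrass divisions in Lemma~\ref{lem:lift}. We have not made the constants explicit. The exponent $K$ in Theorem II depends on $\psi$, and we do not claim that it is optimal.

Khovanskii's problem, studied in \cite{BN2,Bin2}, concerns the number of isolated solutions born when a non-isolated solution is deformed. Theorem II bounds the distance to a non-isolated zero set, but it does not bound this number. Whether the number is $O(d^\kappa)$ at an arbitrary singular point is not settled here.

\end{document}
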